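\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbf E}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Weak type estimates for rough kernels]{Remarks on weak type $(1,1)$ estimates for rough square functions and maximal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximal function $M_\Omega$, and the Marcinkiewicz integral $\mu_\Omega$ with odd kernel, when $\Omega\in L(\log L)^\alpha(S^{n-1})$ and $\alpha<1$. In the plane both are of weak type $(1,1)$ for every $\alpha>1/3$. In $\R^n$ both can fail to be so for every $\alpha<1/2-2/(n-1)$. Thus the critical exponent depends on the dimension. We also show that $\Omega\in H^1(S^{n-1})$ does not suffice for $\mu_\Omega$ when $n\ge 11$, and give applications to the differentiation of integrals.
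\end{abstract}

\maketitle

\section{Introduction}

This note concerns the size that a rough kernel may have if the associated square function and maximal function are to be of weak type $(1,1)$. Let $n\ge2$, $\Omega\in L^1(S^{n-1})$ and $x'=x/|x|$. Put
$$\psi(x)=|x|^{1-n}\Omega(x')\one(|x|\le1),\qquad \psi_t(x)=t^{-n}\psi(x/t),$$
and define
$$\mu_\Omega(f)(x)=\Big(\int_0^\infty|\psi_t\star f(x)|^2\frac{dt}t\Big)^{1/2},$$
$$M_\Omega(f)(x)=\sup_{r>0}r^{-n}\int_{|y|<r}|f(x-y)\Omega(y')|\,dy,$$
$$T^*_\Omega(f)(x)=\sup_{r>0}\Big|\int_{|y|>r}f(x-y)\Omega(y')|y|^{-n}\,dy\Big|.$$
For $\mu_\Omega$ and $T^*_\Omega$ we assume that $\Omega$ has mean zero. Sato \cite{Sa} showed that the weighted $L^p$ theory of such square functions requires no smoothness of the kernel. His proof uses $M_\Omega$ as a majorant.

By the method of rotations \cite{CZ}, $M_\Omega$ is bounded on $L^p$, $1<p<\infty$, for every $\Omega\in L^1$. So are $\mu_\Omega$ and $T_\Omega^*$ if $\Omega$ is odd. The method breaks down at $p=1$, and Stein \cite{St} asked what is true there for $M_\Omega$.

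R. Fefferman \cite{RF} proved the weak type $(1,1)$ estimate under an entropy condition. Following Christ \cite{Ch}, Christ and Rubio de Francia \cite{CR} proved it for $\Omega\in L\log L$. The same condition suffices for singular integrals (Seeger \cite{Se}), for $\mu_\Omega$ (Fan and Sato \cite{FS}) and for $T^*_\Omega$ (Lai; see \cite{LX}). Recently Chen and Ji \cite{CJ} enlarged the class for $M_\Omega$ by means of Hausdorff--Choquet spaces on the sphere. Among conditions on the distribution function of $\Omega$ alone, $L\log L$ is the weakest we have found in the literature, even for $n=2$.

In the plane the power of the logarithm can be lowered to any number greater than $1/3$.

\begin{theorem}
Let $n=2$ and $\Omega\in L(\log L)^\alpha(S^1)$ for some $\alpha>1/3$. Then $M_\Omega$ is of weak type $(1,1)$. If $\Omega$ is odd, the same is true of $\mu_\Omega$.
\end{theorem}

Without oddness, $\alpha\ge1/2$ is needed already for the $L^2$-boundedness of $\mu_\Omega$ (Walsh \cite{W}). In higher dimensions a positive power of the logarithm is indispensable for the weak type estimate, although none is needed for $p>1$.

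\begin{theorem}
Let $n\ge6$ and
$$0\le\alpha<\frac12-\frac2{n-1}.$$
There is an odd $\Omega\in L(\log L)^\alpha(S^{n-1})$ for which none of $M_\Omega$, $\mu_\Omega$, $T^*_\Omega$ is of weak type $(1,1)$.
\end{theorem}

Hence Theorem 1 is false for $n\ge14$, and no exponent below $1/2$ works in all dimensions.

The operator $\mu_\Omega$ is also bounded on $L^p$, $1<p<\infty$, when $\Omega$ lies in the Hardy space $H^1(S^{n-1})$ (Ding, Fan and Pan \cite{DFP}). In high dimensions this has no counterpart at $p=1$.

\begin{theorem}
If $n\ge11$, there is $\Omega\in H^1(S^{n-1})$ with mean zero such that $\mu_\Omega$ is not of weak type $(1,1)$.
\end{theorem}

The theorems rest on two quantitative statements. We write $\|G\|_{\rm w}$ for the weak type $(1,1)$ constant of an operator $G$.

\begin{proposition}
Let $n=2$, $m\ge2$, $\|\Omega\|_1\le1$ and $\|\Omega\|_\infty\le2^m$. Then
$$\|M_\Omega\|_{\rm w}\le Cm^{1/3}(\log m)^4 .$$
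The same bound holds for $\mu_\Omega$ if $\Omega$ is odd.
\end{proposition}

\begin{proposition}
Let $d\ge3$, let $R$ be a large integer and put $k=\lfloor R^{d/2}\rfloor$. There exist
\begin{enumerate}
\item distinct numbers $r_1,\dots,r_k>0$, and $\beta\in(0,1/10)$ with $\log(1/\beta)\le Ck^2\log R$;
\item a measure $\nu$ on $\{\theta\in\R^d:|\theta|<1/10\}$ which is the arithmetic mean of the normalized Lebesgue measures of $R^{dk}$ cubes of side $\beta$;
\item a $\Z^{d+1}$-periodic function $f$ on $\R^d\times\R$ with mean $1$ and $0\le f\le\beta^{-2}$;
\item a $\Z^{d+1}$-periodic set $E$ of density at least $ckR^{-d-1}$,
\end{enumerate}
such that for every $(x,z)\in E$ there is $j$ with
\begin{align}
\int\!\!\int_{r_j/5}^{3r_j/5}f(x-s\theta,z-s)\,ds\,d\nu(\theta)&\ge cR^{d-1}r_j,\label{fw}\\
\int\!\!\int_{-2r_j}^{0}f(x-s\theta,z-s)\,ds\,d\nu(\theta)&\le Ckr_j.\label{bw}
\end{align}
The constants $c,C>0$ depend only on $d$.
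\end{proposition}

Proposition 1 is proved in \S2. We use Christ's $TT^*$ computation \cite{Ch} and a selection by density in the manner of C. Fefferman \cite{CF}. As in Seeger, Tao and Wright \cite{STW}, the scales are divided into three ranges, treated by an exceptional set, in $L^1$ and in $L^2$. The exponent $1/3$ arises because giving up $A$ scales in $L^1$ allows $A$ angular scales to be estimated at once in $L^2$.

In \S3 we prove Proposition 2 by a random construction governed by a critical branching process. Critical percolation on a tree of directions was used for Kakeya sets by Bateman and Katz \cite{BK}. The theorems are deduced in \S4, and \S5 contains applications.

\begin{remark}
We do not determine the critical exponent in any dimension. In particular, we do not know whether $L(\log L)^{1/2}$ is sufficient for $n\ge3$.
\end{remark}

\section{Proof of Proposition 1}

Let $v_\theta=(1,\theta)$. For a function $h$ on $\R$ write
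$$h_j(t)=2^{-j}h(2^{-j}t),\qquad h\star_\theta f(x)=\int h(t)f(x-tv_\theta)\,dt.$$
Cutting the circle into eight arcs and substituting $y=tv_\theta$, we are reduced to the operators
$$K_jf=\int h^\theta_j\star_\theta f\,d\nu(\theta),\qquad j\in\Z .$$
Here $d\nu=\omega\,d\theta$, where $\omega$ is supported in $[0,1]$, $0\le\omega\le2^m$ and $\int\omega\le1$. We may take $m$ to be a large integer. There are two cases.
\begin{itemize}
\item[(M)] $Gf=\sup_j|K_jf|$, and $h^\theta=\phi$ is a fixed non-negative smooth function of integral $1$, supported in $[1/2,4]$ and positive on $[1,2]$.
\item[(S)] $Gf=(\sum_j|K_jf|^2)^{1/2}$, and $h^\theta$ takes values in $L^2([1,2],dr/r)$:
$$h^\theta(t)(r)=e(\theta)\,r^{-1}\sgn(t)\,\one(|tv_\theta|\le r),\qquad |e(\theta)|\le1.$$
\end{itemize}
In both cases $\|Gf\|_2\le C\|f\|_2$, by Minkowski's inequality and the one-dimensional theory. It is enough to consider bounded $f$ with compact support.

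Let $0<\epsilon<1/2$. In case (M) put $h^{\theta,\epsilon}=\phi$. In case (S) let $h^{\theta,\epsilon}$ be the convolution of $h^\theta(t)\one(|t|>2\epsilon)$ with an even mollifier supported in $[-\epsilon,\epsilon]$. Then $h^{\theta,\epsilon}$ is supported in $\{\epsilon\le|t|\le4\}$ and
\begin{equation}\label{moll}
|h^{\theta,\epsilon}|\le C,\qquad|(h^{\theta,\epsilon})'|\le C/\epsilon,\qquad\|h^\theta-h^{\theta,\epsilon}\|_1\le C\epsilon^{1/2}.
\end{equation}

For $\theta\ne\theta'$ a change of variables gives
$$\langle u\star_\theta g,\,w\star_{\theta'}g'\rangle=\iint g(y)\overline{g'(y')}\,\Gamma(y'-y)\,dy\,dy',$$
where
\begin{equation}\label{gam}
\Gamma(tv_\theta-t'v_{\theta'})=|\theta-\theta'|^{-1}\langle u(t),w(t')\rangle .
\end{equation}
Nearly parallel directions are handled by the next lemma.

\begin{lemma}
Let $a\le b$ and suppose that
$$|u^\theta(t)|\le2^{-a}\one(\epsilon2^a\le|t|\le2^{a+2}),\qquad|w^\theta(t)|\le2^{-b}\one(|t|\le2^{b+2}).$$
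Let $J$ be an interval and $P\subset J\times J$. Suppose that for $(\theta,\theta')\in P$ the number $r=|\theta-\theta'|$ satisfies $0<r\le\eta$ and $\nu([\theta'-r,\theta'+r])\le Hr$. Let $|g^\theta|\le F$, where $F$ has mean at most $D$ on all translates of the sets
$$\Pi_{\theta'}=\{x:|x_1|\le2^{b+3},\ |x_2-\theta'x_1|\le2^{a+2}\eta\},\qquad\theta'\in J.$$
Then
$$\iint_P|\langle u^\theta\star_\theta g^\theta,\,w^{\theta'}\star_{\theta'}g^{\theta'}\rangle|\,d\nu(\theta)\,d\nu(\theta')\le C\epsilon^{-1}H\eta D\,\nu(J)\|F\|_1.$$
\end{lemma}

\begin{proof}
Fix $\theta'$ and $x$, and put $\rho=2^{-a-2}|x_2-\theta'x_1|$. If $x=tv_\theta-t'v_{\theta'}$, then $x_2-\theta'x_1=t(\theta-\theta')$. So for $(\theta,\theta')\in P$, the kernel $\Gamma(x)$ vanishes unless $x\in\Pi_{\theta'}$ and $\rho\le|\theta-\theta'|\le4\rho/\epsilon$. These $\theta$ form a set of $\nu$-measure at most $4H\rho/\epsilon$, on which $|\Gamma(x)|\le2^{-a-b}/\rho$. Thus the integral of $|\Gamma(x)|$ in $\theta$ is at most $4\epsilon^{-1}H2^{-a-b}\one_{\Pi_{\theta'}}(x)$. Since $|\Pi_{\theta'}|\le C2^{a+b}\eta$, the lemma follows.
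\end{proof}

Let $L$ be the power of $2$ with $10m\le L<20m$. Let $G^i$ be defined like $G$, with $j$ restricted to $W_i=[iL,(i+1)L)$. The main point is the following.

\begin{lemma}
$\|G^i\|_{\rm w}\le Cm^{1/3}(\log m)^4$.
\end{lemma}

We first show that this implies Proposition 1. Write $f=f_0+\sum_kB_k$ for the Calder\'on--Zygmund decomposition at height $1$, where $B_k$ collects the bad functions on squares of side $2^k$. The term $f_0$ is handled in $L^2$. Outside a set of measure $C\|f\|_1$ we have $K_jB_k=0$ for all $j\le k$.

For $j\in W_i$, the terms with $k\in W_{i-1}\cup W_i$ add up to $K_jb_i$, where $\sum_i\|b_i\|_1\le C\|f\|_1$. By Lemma 2,
$$\Big|\Big\{\sum_i(G^ib_i)^2>1\Big\}\Big|\le\sum_i\int\min\big((G^ib_i)^2,1\big)\le Cm^{1/3}(\log m)^4\|f\|_1 .$$

The remaining terms are of the form $K_jB_{j-s}$ with $s>L$. Take $\epsilon=2^{-s/10}$ and $\eta=2^{-s/4}$, and let $K_j^\epsilon$ be defined with $h^{\theta,\epsilon}$. We claim that
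\begin{equation}\label{far}
\|(K_j-K_j^\epsilon)B_{j-s}\|_1+\|K_j^\epsilon B_{j-s}\|_2^2\le C2^{-s/20}\|B_{j-s}\|_1 .
\end{equation}
The first term is covered by \eqref{moll}. For the second we may assume $j=0$, and we expand the square as an integral over pairs $(\theta,\theta')$. If $|\theta-\theta'|>\eta$, the kernel \eqref{gam} is supported in a fixed ball and has gradient $O(\epsilon^{-1}\eta^{-2})$. By the cancellation of the bad functions, these pairs contribute at most $C2^{-s}\epsilon^{-1}\eta^{-2}\|B_{-s}\|_1$. The other pairs contribute at most $C2^m\epsilon^{-1}\eta\|B_{-s}\|_1$, by Lemma 1 with $H=2^{m+1}$ and $D=C$. As $s>10m$, we get \eqref{far}. Summing in $j$, and then in $s$ by Minkowski's inequality, we obtain Proposition 1.

\begin{proof}[Proof of Lemma 2]
By dilation and homogeneity it suffices to estimate $|\{G^0f>1\}|$ for $f\ge0$. Put $A=\lceil m^{1/3}\rceil$ and $\epsilon=m^{-2}$.

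\smallskip
\emph{Step 1. Intervals of slopes.} Let $\omega^*$ be the uncentered maximal function of $\omega$. Put $O_0=(-1,2)$ and $O_l=\{\omega^*>2^{lA}\}$ for $l\ge1$. These open sets decrease, and they are empty for $lA\ge m$. Let $\mathcal J$ be the family of their components, each labelled with its $l$, and put $a_J=2^{lA}|J|$. The endpoints of $J$ lie outside $O_l$, and $|O_l|\le3\cdot2^{-lA}$. Hence
\begin{equation}\label{aJ}
\nu(J)\le a_J,\qquad\sum_{J\in\mathcal J}a_J\le Cm/A .
\end{equation}
If $c_J$ is the center of $J$, we call $(x_1,(x_2-c_Jx_1)/|J|)$ the $J$-coordinates. A $J$-square is a dyadic square in these coordinates. For $\theta\in J$ the vector $v_\theta$ becomes $(1,s)$ with $|s|\le1/2$.

\smallskip
\emph{Step 2. A stopping time.} Give $\R^2\times[0,1]$ the measure $d\lambda=f(y)\,dy\,d\nu(\theta)$. Let $k$ run from $L$ down to $-3A$. For each $k$, go through the pairs $(J,S)$ in any order, where $S$ is a $J$-square of side $2^k$. If the part of $S\times J$ not yet removed has $\lambda$-measure greater than $|S|/A$, select $S$, remove that part, and put $\tau(y,\theta)=k$ on it. Put $\tau=-\infty$ at points that are never removed.

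Let $E$ be the union of the sets $9S$ over the selected $S$. The removed parts are disjoint, so $|E|\le CA\|f\|_1$. Moreover
\begin{equation}\label{inE}
y+tv_\theta\in E\qquad\text{if }j\le\tau(y,\theta)\text{ and }|t|\le2^{j+2}.
\end{equation}
For every $J$-square $S$ of side $2^k$, $-3A\le k\le L$, we have
\begin{equation}\label{rem}
\lambda\{(y,\theta)\in S\times J:\tau(y,\theta)<k\}\le|S|/A .
\end{equation}

For $\theta\in J$, let $D_J(y,\theta)$ be the largest mean of $f$ over the $J$-squares containing $y$ of side $2^k$, where $-3A\le k\le L$ and $k>\tau(y,\theta)$. It is $0$ if there is no such $k$. We have
\begin{equation}\label{DJ}
\lambda\{(y,\theta):\theta\in J,\ Aa_JD_J(y,\theta)>\gamma\}\le a_J\|f\|_1/\gamma\qquad(\gamma>0).
\end{equation}
Indeed, take the maximal $J$-squares in this range of sizes on which the mean of $f$ exceeds $\gamma/(Aa_J)$. Their total area is at most $Aa_J\|f\|_1/\gamma$, and the corresponding sets in \eqref{rem} cover the set in \eqref{DJ}.

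Let $Z$ be the set of $(y,\theta)$ such that $Aa_JD_J(y,\theta)>m^2$ for some $J\ni\theta$. By \eqref{aJ} and \eqref{DJ}, $\lambda(Z)\le C\|f\|_1/m$. For $0\le j\le L$ define
$$g_j^\theta(y)=f(y)\,\one\big(\tau(y,\theta)<j-3A,\ (y,\theta)\notin Z\big).$$
This increases with $j$. For a family $g=(g^\theta)$ write $\mathcal K_jg=\int h_j^{\theta,\epsilon}\star_\theta g^\theta\,d\nu(\theta)$. Each $(y,\theta)$ satisfies $j-3A\le\tau<j$ for at most $3A$ values of $j$. So \eqref{moll}, \eqref{inE} and the bound for $\lambda(Z)$ give
\begin{equation}\label{L1}
\sum_{0\le j<L}\|K_jf-\mathcal K_jg_j\|_{L^1(\R^2\setminus E)}\le CA\|f\|_1 .
\end{equation}

\smallskip
\emph{Step 3. Reduction to an $L^2$-estimate.} Let $0\le j_0<\dots<j_q\le L$ be integers. For $0\le i<q$ put $u_i^\theta=h_{j_i}^{\theta,\epsilon}$ in case (S) and $u_i^\theta=\phi_{j_i}-\phi_{j_{i+1}}$ in case (M). Let $F_i^\theta=u_i^\theta\star_\theta g^\theta_{j_i}$. We shall prove
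\begin{equation}\label{L2}
\sum_i\Big\|\int F_i^\theta\,d\nu(\theta)\Big\|_2^2\le CmA^{-2}(\log m)^2\|f\|_1 .
\end{equation}
Note that $mA^{-2}\le m^{1/3}$. In case (S), the lemma follows from \eqref{L2} with $j_i=i$, together with \eqref{L1} and the bound for $|E|$.

In case (M), positivity gives $\mathcal K_ag_a\le\mathcal K_bg_b+(\mathcal K_a-\mathcal K_b)g_a$ for $a<b$. Every interval $[j,L)$ is a disjoint union of dyadic intervals of different lengths. Therefore
$$\sup_{0\le j<L}\mathcal K_jg_j\le\mathcal K_Lg_L+\sum_{\ell}\Big(\sum_{b-a=\ell}|(\mathcal K_a-\mathcal K_b)g_a|^2\Big)^{1/2},$$
where $\ell=1,2,4,\dots,L$ and $[a,b)$ runs over the dyadic subintervals of $[0,L)$. The first term has $L^1$-norm at most $\|f\|_1$. Applying \eqref{L2} to each of the $O(\log m)$ other terms, we again get the lemma.

To prove \eqref{L2}, expand the squares as integrals over pairs $\theta\ne\theta'$. Take the largest $l$ for which $\theta$ and $\theta'$ lie in one component $J$ of $O_l$, and assign the pair to $J$. By \eqref{aJ}, it suffices to show that the pairs assigned to $J$ contribute at most
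\begin{equation}\label{goal}
CA^{-1}a_J(\log m)^2\|f\|_1 .
\end{equation}
Fix $J$ and put $\eta=2^{-2A}|J|$.

\smallskip
\emph{Step 4. Pairs with $|\theta-\theta'|\le\eta$.} The segment joining $\theta$ and $\theta'$ contains a point outside $O_{l+1}$. So the hypothesis on $P$ in Lemma 1 holds with $H=2^{(l+1)A+1}$, for both orders of the pair.

Fix $i$. Let $F$ be the restriction of $f$ to those $J$-squares of side $2^{j_i-3A}$ on which its mean is at most $m^2/(Aa_J)$. Then $g_{j_i}^\theta\le F$ for $\theta\in J$. If $j_i\le a\le b$, the parallelogram $\Pi_{\theta'}$ has width at least $2^{j_i-2A}$ in the $J$-coordinates. Thus we may take $D=Cm^2/(Aa_J)$. We apply Lemma 1, to each of the four products in case (M), and sum in $i$. The result is at most
$$CL\epsilon^{-1}H\eta D\,\nu(J)\|f\|_1\le Cm^52^{-A}A^{-1}a_J\|f\|_1,$$
which is bounded by \eqref{goal}.

\smallskip
\emph{Step 5. Pairs with $|\theta-\theta'|>\eta$.} Put $p(\sigma)=(1+\sigma^2)^{-1}$ and
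$$\Delta_i(\sigma)=p(2^{j_i}\sigma)-p(2^{j_{i+1}}\sigma).$$
Then $\Delta_i(\sigma)^{1/2}$ is comparable to $\min(2^{j_{i+1}}|\sigma|,1,|2^{j_i}\sigma|^{-1})$. Using the cancellation of $u_i^\theta$, and in case (S) the bounded variation of each $h^\theta(\cdot)(r)$, we find
$$|\widehat{u_i^\theta}(\sigma)|\le C\Delta_i(\sigma)^{1/2}(1+\epsilon2^{j_i}|\sigma|)^{-4}.$$
Let $|\xi|_J$ be the Euclidean norm in the coordinates dual to the $J$-coordinates. For the present pairs,
$$|\xi|_J\le C2^{2A}\max\big(|\langle\xi,v_\theta\rangle|,|\langle\xi,v_{\theta'}\rangle|\big).$$
Put
$$P_i(\xi)=p(2^{j_i-3A}|\xi|_J)^2,\qquad Q_i^\theta(\xi)=p(2^{j_i}\langle\xi,v_\theta\rangle)P_i(\xi).$$
Since $\epsilon\ge2^{-A}$, we have
$$|\widehat{u_i^\theta}(\langle\xi,v_\theta\rangle)|\,|\widehat{u_i^{\theta'}}(\langle\xi,v_{\theta'}\rangle)|\le C\Delta_i(\langle\xi,v_\theta\rangle)^{1/2}\Delta_i(\langle\xi,v_{\theta'}\rangle)^{1/2}P_i(\xi).$$
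Also $\Delta_i(\langle\xi,v_\theta\rangle)P_i\le Q_i^\theta-Q_{i+1}^\theta$, because $P_{i+1}\le P_i$. For a sequence $\varphi=(\varphi_i)$ define a seminorm by
$$N_\theta(\varphi)^2=\sum_{0\le i<q}\int(Q_i^\theta-Q_{i+1}^\theta)|\hat\varphi_i|^2\,d\xi,$$
and let $\mathbf g^\theta=(g^\theta_{j_i})_i$. Plancherel's theorem and Schwarz's inequality give
\begin{equation}\label{NN}
\sum_i|\langle F_i^\theta,F_i^{\theta'}\rangle|\le CN_\theta(\mathbf g^\theta)N_{\theta'}(\mathbf g^{\theta'}).
\end{equation}

Suppose that $0=\varphi_{-1}\le\varphi_0\le\dots\le\varphi_{q-1}$, and that $\varphi_i$ has mean at most $D$ on every $J$-square of side $2^{j_i-3A}$. In the $J$-coordinates, the inverse Fourier transform of $P_i$ is the dilate to that scale of a Bessel kernel which is positive, bounded and exponentially decreasing. The kernel $\check Q_i^\theta$ is its convolution with a probability measure on the line $\R v_\theta$. Hence $\check Q_i^\theta\ge0$ and $\check Q_i^\theta\star\varphi_i\le CD$. Summation by parts yields
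\begin{equation}\label{abel}
N_\theta(\varphi)^2\le\sum_i\big\langle\check Q_i^\theta\star(\varphi_i+\varphi_{i-1}),\ \varphi_i-\varphi_{i-1}\big\rangle\le CD\|\varphi_{q-1}\|_1 .
\end{equation}

Now split $\mathbf g^\theta=\sum_\gamma\mathbf g^{\theta,\gamma}$, where $\gamma$ runs over the powers of $2$ in $[1,2m^2]$. Here $\mathbf g^{\theta,\gamma}$ is the part on which $\gamma/2<Aa_JD_J(y,\theta)\le\gamma$, the lower bound being dropped for $\gamma=1$.

If $g^\theta_{j_i}(y)\ne0$, then $j_i-3A>\tau(y,\theta)$. So \eqref{abel} applies to $\mathbf g^{\theta,\gamma}$ with $D=\gamma/(Aa_J)$. By \eqref{DJ}, or by \eqref{aJ} when $\gamma=1$,
$$\int_JN_\theta(\mathbf g^{\theta,\gamma})^2\,d\nu(\theta)\le C\frac{\gamma}{Aa_J}\cdot\frac{a_J\|f\|_1}\gamma=\frac{C\|f\|_1}A .$$
There are $O(\log m)$ values of $\gamma$. Thus, by Schwarz's inequality,
$$\Big(\int_JN_\theta(\mathbf g^\theta)\,d\nu(\theta)\Big)^2\le CA^{-1}a_J(\log m)^2\|f\|_1 .$$
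With \eqref{NN} this gives \eqref{goal}, and Lemma 2 is proved.
\end{proof}

\section{Proof of Proposition 2}

The directions will be the leaves of a tree of depth $k$. At most times the branches which meet the support of $f$ form a critical branching process. For each $j$, however, there is a short range of times at which all $R^d$ children of a vertex of depth $j-1$ can meet it together.

\smallskip
\emph{Step 1. The construction.} Put
$$Q=R^{2d},\quad N=Q^{k+2},\quad\beta=N^{-k-1},\quad T_l=Q^{k+1-l},\quad r_l=T_l/R .$$
In the torus $\R^d/\Z^d$ consider the cubes
$$U=[0,1/R]^d,\qquad U^\pm=[\mp Q^{-1/2},\ 1/R\pm Q^{-1/2}]^d,$$
and define
$$f(x,z)=R^{dk}\beta^{-1}\,\one\big(\operatorname{dist}(z,\Z)\le\beta/2\big)\prod_{l=1}^k\one_U(N^lx).$$
Then (1) holds, and so does (3), because $R$ divides $N$.

A \emph{word} is a sequence $v=(\omega_1,\dots,\omega_l)$ with $0\le l\le k$ and letters $\omega_i\in\{1,\dots,R\}^d$. We write $|v|=l$, and $v|i$ for the prefix of length $i$. Words of length $k$ are \emph{leaves}. For $|v|<k$ let $\pi_v$ be independent random vectors, uniformly distributed in $\{1,\dots,Q\}^d$. To a leaf $w=(\omega_1,\dots,\omega_k)$ we attach
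$$\theta_w=\sum_{l=1}^kN^{-l}\big(\pi_{w|l-1}+\omega_l-\omega_l/T_l\big).$$
Let $\nu$ be the mean of the normalized Lebesgue measures of the cubes $\theta_w+[0,\beta]^d$. This satisfies (2).

Since each $T_i$ divides $N$,
$$N^l\theta_w=n_{w|l-1}+\omega_l-\omega_l/T_l+O(Q/N).$$
Here $n_v\in\Z^d$, and $n_v-\pi_v$ depends only on $v$ and on the $\pi_{v'}$ with $v'$ a proper prefix of $v$. Fix $(x,z)$ and put
$$X_v=N^{|v|+1}x-zn_v\in\R^d/\Z^d .$$
Let $t\in z+\Z$, $|t|\le T_1$, $|s-t|\le\beta/2$ and $\theta\in\theta_w+[0,\beta]^d$. Then
\begin{equation}\label{phase}
N^l(x-s\theta)\equiv X_{w|l-1}-(z-t/T_l)\omega_l+O(1/Q)\pmod{\Z^d}.
\end{equation}
Let $\mathcal A_l^\pm(w,t)$ be the event
$$X_{w|l-1}\in U^\pm+(z-t/T_l)\omega_l .$$
The quantity
\begin{equation}\label{unit}
R^{-dk}\int_{|s-t|\le1/2}f(x-s\theta,z-s)\,ds
\end{equation}
lies in $[0,1]$. By \eqref{phase}, it equals $1$ if $\mathcal A_l^-(w,t)$ holds for all $l$, and it vanishes unless $\mathcal A_l^+(w,t)$ holds for all $l$.

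\smallskip
\emph{Step 2. The choice of $z$.} By the Erd\H os--Tur\'an inequality, the discrepancy of $z,2z,\dots,Qz$ modulo $1$ has integral $O(Q^{-1}\log^2Q)$ over $0\le z\le1$. Hence the set $\mathcal Z$ of $z\in[\frac1{4R},\frac1{2R}]$ for which the discrepancy is at most $Q^{-1/2}=R^{-d}$ has measure at least $1/(5R)$. From now on $z\in\mathcal Z$. We shall use two facts.

(a) Given all $\pi_{v'}$ with $v'\ne v$ and $|v'|\le|v|$, the point $X_v$ is a translate of $-z\pi_v$. So it falls in a given cube $B$ of side at least $1/(3R)$ with probability $|B|(1+O(R^{1-d}))$. Integrating out the longest words first, we may multiply these probabilities over distinct words, and a product of $O(k)$ error factors is $1+o(1)$. For $B=U^\pm$ the probability is $R^{-d}(1+O(R^{1-d}))$, which balances the $R^d$ choices of a letter.

(b) If $\frac1{4R}\le\sigma\le\frac3R$, the sets $U^++\sigma\omega$, $\omega\in\{1,\dots,R\}^d$, have bounded overlap. This is because the points $\sigma\omega$ are $\frac1{4R}$-separated and lie in $[0,3]^d$.

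\smallskip
\emph{Step 3. Marked words.} Call $v=(\omega_1,\dots,\omega_{j-1})$, $1\le j\le k$, \emph{marked} if
$$X_{v|l-1}\in U^-+z\omega_l\quad(1\le l<j),\qquad X_v\in\big[\tfrac1{3R},\tfrac2{3R}\big]^d .$$
This event belongs to the $\sigma$-field $\mathcal F_v$ generated by the $\pi_{v'}$ with $v'$ a prefix of $v$, including $v$ itself. Let $Y$ be the number of marked words. We claim that
\begin{equation}\label{Y}
\E Y\ge ckR^{-d},\qquad\E Y^2\le C\,\E Y .
\end{equation}
The first inequality follows from (a).

For the second, condition on $\mathcal F_v$ and count the marked $v'\ne v$ with $|v'|\ge|v|$. Let $l$ be the first index for which $v'|l$ is not a prefix of $v$. There are at most $k^2$ choices for $l$ and $|v'|$. By (b), there are at most $C$ choices for the $l$th letter of $v'$. For each choice the expected number of marked $v'$ is at most $CR^{-d}$, by (a). Since $k^2\le R^d$, this proves \eqref{Y}.

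\begin{lemma}
Let $|v|=j-1$. On the event that $v$ is marked, the conditional probability, given $\mathcal F_v$, that \eqref{fw} and \eqref{bw} both hold is at least $c$.
\end{lemma}

\begin{proof}
Let
$$I=\{t\in z+\Z:|t-zT_j|\le T_j/(4R^2)\}.$$
This set has about $r_j/(2R)$ elements, and its $1$-neighborhood lies in $[r_j/5,3r_j/5]$.

Let $t\in I$ and let $w$ be a leaf extending $v$. The coordinates of $(z-t/T_j)\omega_j$ are at most $1/(4R)$ in absolute value. So $\mathcal A^-_j(w,t)$ holds \emph{whatever the letter $\omega_j$ is}. For $l<j$ we have $t\omega_l/T_l=O(R/Q)=o(Q^{-1/2})$, so the marking puts the right side of \eqref{phase} in $U$. Hence \eqref{unit} equals $1$ as soon as $\mathcal A^-_l(w,t)$ holds for all $l>j$. The left side of \eqref{fw} is therefore at least $R^d\,\#I\cdot W$, where
$$W=\frac1{R^d\,\#I}\sum_{t\in I}\ \sum_{w\text{ extending }v}\ \prod_{l>j}\one\big(\mathcal A_l^-(w,t)\big).$$
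By (a), $\E(W\mid\mathcal F_v)\ge1/2$. We show that $\E(W^2\mid\mathcal F_v)\le C$.

Expand the square as a sum over $(t,w)$ and $(t',w')$. Let $l\ge j$ be the first place at which $w$ and $w'$ differ, with $l=k+1$ if $w=w'$. The terms with $l=j$ contribute at most $C$, by (a).

Let $l>j$. The common letter $\omega_j$ gives a factor $R^d$. At the place $l$, if $l\le k$, we keep only one of the two events, and the two letters give a factor $CR^d$. These two factors cancel the normalization $R^{-2d}$. The later places give a bounded factor.

At a place $i$ with $j<i<l$, both $\mathcal A^-_i(w,t)$ and $\mathcal A_i^-(w,t')$ must hold. This forces
\begin{equation}\label{lac}
\operatorname{dist}\big((t-t')\omega_{i,1}/T_i,\ \Z\big)\le1/R,
\end{equation}
where $\omega_{i,1}$ is the first coordinate of $\omega_i$. For fixed $t'$, \eqref{lac} confines $t$ to a periodic union of intervals of density $2/R$. The period is at most $T_i$, and the intervals have length at least $T_i/R^2\ge T_{i+1}\ge1$. Also $\#I\ge T_{j+1}$. By induction on $i$, the proportion of $t\in I$ that satisfy \eqref{lac} for all $j<i<l$ is at most $(C/R)^{l-j-1}$, uniformly in $t'$ and the letters. Thus, by (a),
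$$\E(W^2\mid\mathcal F_v)\le C+C\sum_{l>j}(C/R)^{l-j-1}\le C .$$
By the Paley--Zygmund inequality, $W\ge1/4$ with conditional probability at least some $c_0>0$. In that event \eqref{fw} holds.

Next let $t\in z+\Z$ and $-2r_j-1\le t<0$. Then $\frac1{4R}\le z-t/T_l\le\frac3R$ for all $l\le j$. We count the leaves $w$ for which $\mathcal A^+_i(w,t)$ holds for all $i$. Let $l\le j$ be the first index for which $w|l$ is not a prefix of $v$. By (b) there are at most $C$ choices of $\omega_l$. By (a) each choice has a bounded expected number of continuations. So the conditional expectation of the count is at most $Ck$, and that of the left side of \eqref{bw} is at most $Ckr_j$. By Markov's inequality, \eqref{bw} with a large constant fails with conditional probability at most $c_0/2$.
\end{proof}

Let $Y'\le Y$ count the marked words $v$ for which \eqref{fw} and \eqref{bw} hold with $j=|v|+1$. By Lemma 3 and \eqref{Y},
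$$\mathbf P(Y'\ge1)\ge\frac{(\E Y')^2}{\E Y^2}\ge ckR^{-d}.$$
We integrate this over $(x,z)\in[0,1]^d\times\mathcal Z$. For some choice of the $\pi_v$, the periodic set $E$ on which \eqref{fw} and \eqref{bw} hold for some $j$ then has density at least $ckR^{-d-1}$. Proposition 2 is proved.

\section{Proofs of Theorems 1, 2 and 3}

\begin{proof}[Proof of Theorem 1]
Let $\Omega_1$ be the part of $\Omega$ where $|\Omega|\le4$. For $i\ge2$ let $\Omega_i$ be the part where $2^{2^{i-1}}<|\Omega|\le2^{2^i}$. These parts are odd if $\Omega$ is. Put $c_i=\|\Omega_i\|_1+2^{-i}$ and apply Proposition 1 to $\Omega_i/c_i$ with $m=2^{i+1}$. With $G$ standing for $M$ or $\mu$, we get
$$|\{G_\Omega f>2\}|\le\sum_i|\{G_{\Omega_i}f>i^{-2}\}|\le C\|f\|_1\sum_ic_i2^{i/3}i^6 .$$
The series converges since $\alpha>1/3$.
\end{proof}

For the other two theorems we use Baire's theorem in the following form.

\begin{lemma}
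Let $X$ be a Banach space continuously embedded in $L^1(S^{n-1})$, and let $G$ be $M$, $\mu$ or $T^*$. If $\|G_\Omega\|_{\rm w}$ is unbounded on the unit ball of $X$, then $\{\Omega:\|G_\Omega\|_{\rm w}<\infty\}$ is of the first category in $X$.
\end{lemma}

\begin{proof}
We test on bounded functions with compact support. By Fatou's lemma the sets $\{\Omega:\|G_\Omega\|_{\rm w}\le K\}$ are closed. Since $G_{\Omega-\Omega'}f\le G_\Omega f+G_{\Omega'}f$, none of them can contain a ball.
\end{proof}

In the next two proofs only a bounded range of radii occurs. So periodic test functions may be cut off to large cubes, and measures may be replaced by densities.

\begin{proof}[Proof of Theorem 2]
Apply Proposition 2 with $d=n-1$. Let $\Omega_R^+$ be the density of the image of $\nu$ under $\theta\mapsto v/|v|$, where $v=(\theta,1)$. Put $\Omega_R(e)=\Omega^+_R(e)-\Omega_R^+(-e)$. Then $\|\Omega_R\|_1=2$ and $\|\Omega_R\|_\infty\le C\beta^{-d}$, so that
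\begin{equation}\label{orl}
\|\Omega_R\|_{L(\log L)^\alpha}\le C(k^2\log R)^\alpha .
\end{equation}
For the corresponding $\psi$,
$$\psi_r\star f(x,z)=\frac1r\int\!\!\int_{|sv|\le r}\sgn(s)\,f(x-s\theta,z-s)\,|v|\,ds\,d\nu(\theta).$$
If $(x,z)\in E$ and $r_j\le r\le2r_j$, with $j$ as in Proposition 2, this is at least $cR^{d-1}-Ck\ge c'R^{d-1}$.

We have $|\psi_r\star f|\le CM_{\Omega_R}f$ by a dyadic decomposition. We also have $|\psi_r\star f|\le2T^*_{\Omega_R}f$, since $\psi_r\star f$ is the mean over $0<s<r$ of the singular integrals over $\{s<|y|<r\}$. So each of the three operators is at least $cR^{d-1}$ on $E$, and its weak type constant is at least
\begin{equation}\label{low}
ckR^{-2}\ge c'k^{1-4/d}.
\end{equation}
The hypothesis on $\alpha$ says that $2\alpha<1-4/d$. By \eqref{orl} and \eqref{low}, Lemma 4 applies to all three operators, with $X$ the space of odd functions in $L(\log L)^\alpha$.
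\end{proof}

\begin{proof}[Proof of Theorem 3]
Apply Proposition 2 with $d=n-2\ge9$, and write the points of $\R^n$ as $(y,x,z)$ with $y\in\R$. Let $\theta$ have law $\nu$, and let $\sigma$ be independent of $\theta$ and uniform on $[1/2,1]$. Put $v_\pm=(\pm\beta\sigma,\theta,1)$. Let $\Omega^\pm$ be the density of $v_\pm/|v_\pm|$, and let $\Omega=\Omega^+-\Omega^-$.

Then $\Omega$ is the mean of $R^{dk}$ functions of integral zero, each supported in a cap of radius $C\beta$ and bounded by $C\beta^{1-n}$. Hence $\|\Omega\|_{H^1}\le C$.

For signs $\varepsilon_j$ put
$$F(y,x,z)=k^{-1/2}\sum_{j=1}^k\varepsilon_je^{i\xi_jy}f(x,z),\qquad\xi_j=(2\beta r_j)^{-1}.$$
The $\xi_j$ are distinct, so $|F|$ has mean at most $2$ on large cubes. We have
$$\psi_r\star F=k^{-1/2}\sum_j\varepsilon_je^{i\xi_jy}c_j(r),$$
where
$$c_j(r)=-\frac{2i}r\,\E\int_0^{r/|v_+|}\sin\Big(\frac{\sigma s}{2r_j}\Big)f(x-s\theta,z-s)\,|v_+|\,ds .$$
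Let $(x,z)\in E$, let $j$ be as in Proposition 2, and let $r_j\le r\le2r_j$. The sine is non-negative throughout the range of integration and is bounded below on $[r_j/5,3r_j/5]$. So $|c_j(r)|\ge cR^{d-1}$ by \eqref{fw}.

Reversing $\varepsilon_j$ thus changes $\psi_r\star F$ by at least $ck^{-1/2}R^{d-1}$ in the norm of $L^2([r_j,2r_j],dr/r)$. It follows that $\mu_\Omega F(y,x,z)\ge ck^{-1/2}R^{d-1}$ for at least half of the choices of signs. By Fubini's theorem,
$$\|\mu_\Omega\|_{\rm w}\ge ck^{1/2}R^{-2}\ge c'R^{d/4-2}.$$
This tends to infinity with $R$, and Lemma 4 applies.
\end{proof}

\section{Applications}

We first consider differentiation of integrals. For $\Omega\ge0$ normalized by $\int_{|y|<1}\Omega(y')\,dy=1$, put
$$A_r f(x)=r^{-n}\int_{|y|<r}f(x-y)\Omega(y')\,dy .$$

\begin{corollary}
\textup{(1)} If $n=2$ and $\Omega\in L(\log L)^\alpha$ with $\alpha>1/3$, then $A_rf\to f$ almost everywhere as $r\to0$, for every locally integrable $f$.

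\textup{(2)} Let $n\ge6$, $\alpha,\alpha'\ge0$ and $\alpha+\alpha'<\frac12-\frac2{n-1}$. There are $\Omega\in L(\log L)^\alpha$ and $f\ge0$, locally in $L(\log L)^{\alpha'}$, such that $\limsup_{r\to0}A_rf=\infty$ almost everywhere.
\end{corollary}

\begin{proof}
Part (1) follows from Theorem 1 by the usual density argument.

For (2), let $d=n-1$ and let $R$ run over the large powers of $2$. By a random choice, $O(k^{-1}R^{d+1}\log R)$ translates of the set $E$ of Proposition 2 cover the torus up to measure $1/R$. Let $F_R$ be $R^{1-d}$ times the sum of the corresponding translates of the function in Proposition 2. Its norm in $L(\log L)^{\alpha'}$ of the torus is at most $CR^2k^{2\alpha'-1}(\log R)^2$.

Choose $\delta>0$ with $2+2\delta<\frac d2(1-2\alpha-2\alpha')$, and integers $n_R\ge R\max_jr_j$. Put
$$\Omega=c\sum_RR^{-\delta}k^{-2\alpha}\Omega_R^+,\qquad f(x)=\sum_RR^{2\delta}k^{2\alpha}F_R(n_Rx),$$
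where $c$ is the normalizing constant. Both series converge in the required spaces. By \eqref{fw}, $\sup_{r\le1/R}A_rf\ge c'R^\delta$ outside a periodic set of density at most $1/R$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

Finally, let $\Omega$ be the arithmetic mean of $N$ normalized characteristic functions of caps. The summation lemma of Stein and N. Weiss \cite{SW} gives $\|M_\Omega\|_{\rm w}\le C\log N$, and this estimate underlies the entropy condition of \cite{RF}. The next result shows that no smaller power of $\log N$ is valid in all dimensions.

\begin{corollary}
Let $n\ge6$ and $\alpha<1-\frac4{n-1}$. For arbitrarily large $N$ there is such an $\Omega$ with $\|M_\Omega\|_{\rm w}\ge(\log N)^\alpha$.
\end{corollary}

\begin{proof}
The function $\Omega^+_R$ is dominated by a constant multiple of such a mean with $N=R^{dk}$. By \eqref{fw}, the lower bound \eqref{low} holds for $M_{\Omega_R^+}$. Since $\log N=dk\log R$, the conclusion follows.
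\end{proof}

\end{document}
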